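\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\av}{\operatorname*{avg}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Asymptotics for the heat kernel in randomly perforated domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Remove from $\RR^n$ the balls of a fixed radius centred at the points of a Poisson process, and let $\Omega$ be the unbounded component of what is left. We study the Dirichlet heat kernel $p(t,x,y)$ of $\Omega$ for large $t$. In the plane, for every intensity at which $\Omega$ exists, we determine the Martin boundary at infinity outside a countable set of directions: every minimal function has a direction, and all but countably many directions $\theta$ carry exactly one, $h_\theta$. We then show that $p(t,x,y)/p(t,o,o)$ converges in law to $h_\xi(x)h_\xi(y)$, where $\xi$ is a uniform direction independent of the obstacles. Corresponding results hold for the survival probability and for the process conditioned to survive. In every dimension, when the obstacles are subcritical, these ratios almost surely have uncountably many limit points.
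\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Brownian motion in a domain of $\RR^n$, killed at its exit time $T$. Its transition density $p(t,x,y)$ is the Dirichlet heat kernel of $\frac12\Delta$. For an unbounded domain, one wants to know how $p(t,x,y)$ and $\PP_x(T>t)$ depend on $x$ and $y$ when $t$ is large.

The answer is known for cones \cite{BS}, Benedicks domains \cite{CMS99}, exterior domains \cite{CMS00} and multicone domains \cite{CDMPS}. It has the same form each time. After division by a function of $t$, the kernel converges to a combination of products of minimal harmonic functions attached to infinity. Davies \cite{Da} conjectured that such a ratio limit always exists. Positive results are surveyed in \cite{Pi}, and counterexamples have been constructed on graphs \cite{Ko} and on manifolds \cite{Li}.

This paper treats the standard example of a domain with no simple shape at infinity, the complement of Poissonian obstacles. Much is known about the logarithmic decay of the survival probability in this model, and about the distant clearing in which a surviving particle settles. See Sznitman's book \cite{Sz} and, for the lattice model, \cite{DX}. The dependence on $x$ and $y$ is an effect of order one in $\log p$, which those results do not describe. As far as we know, neither the ratio limits nor the Martin boundary had been found in any dimension $n\ge2$.

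Let $\omega$ be a Poisson process of intensity $\nu>0$ in $\RR^n$, $n\ge2$, with law $\mathbf P$. Let $\Ob$ be the union of the closed balls of radius $a>0$ centred at its points. We assume throughout that
\[
\nu<\nu_c(a),
\]
where $\nu_c(a)$ is the critical intensity for percolation of $\Ob$. Then $\RR^n\setminus\Ob$ has exactly one unbounded component $\Omega$. In the plane, this is the whole range of intensities for which an unbounded component exists \cite{MR,ATT}.

From now on $T$, $p$ and the Green function $G$ refer to $\Omega$, and ``almost surely'' refers to the obstacles. Functions on $\Omega$ are extended by zero. Fix a point $o=o(\omega)\in\Omega$ measurably, and put
\[
F_t(x,y)=\frac{p(t,x,y)}{p(t,o,o)},\qquad u_t(x)=\frac{\PP_x(T>t)}{\PP_o(T>t)} .
\]

We first describe the Martin boundary at infinity. Let $\HH$ be the cone of positive harmonic functions in $\Omega$ that vanish continuously on $\partial\Omega$. Proposition \ref{pr:growth} gives a constant $\gamma=\gamma(n,\nu,a)>0$ such that, almost surely, every $h\in\HH$ satisfies $\limsup_{x\to\infty}|x|^{-1}\log h(x)=\gamma$. For a direction $\theta\in\Sp^{n-1}$, set
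\[
\HH_\theta=\{h\in\HH:\ \log h(x)\le \gamma\,\theta\cdot x+o(|x|)\text{ as }x\to\infty\}.
\]
These cones are pairwise disjoint, because a function in two of them would grow at a rate smaller than $\gamma$.

\begin{theorem}\label{th:martin}
Let $n=2$. Almost surely the following hold.
\begin{enumerate}[(i)]
\item Every $\HH_\theta$ is nonempty, and every minimal function of $\HH$ lies in one of them.
\item For $\theta$ outside a countable set $\Ex=\Ex(\omega)$, the cone $\HH_\theta$ consists of the multiples of a single function $h_\theta$ with $h_\theta(o)=1$. This function is minimal and depends continuously on $\theta\in\Sp^1\setminus\Ex$. Moreover,
\[
\frac{G(x,z)}{G(o,z)}\longrightarrow h_\theta(x)\qquad\text{as }z\to\infty\text{ in }\Omega\text{ with }z/|z|\to\theta .
\]
\end{enumerate}
Any fixed direction belongs to $\Ex$ with probability zero.
\end{theorem}

In the next statements, $\Rightarrow$ is convergence in law, and spaces of functions carry the topology of uniform convergence on compact sets. We write $(h\otimes h)(x,y)=h(x)h(y)$.

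\begin{theorem}\label{th:kernel}
Let $n=2$, and let $\xi$ be uniform on $\Sp^1$ and independent of $\omega$. As $t\to\infty$,
\[
(\omega,F_t)\Rightarrow(\omega,h_\xi\otimes h_\xi),\qquad (\omega,u_t)\Rightarrow(\omega,h_\xi).
\]
Moreover, there are directions $\xi_t(\omega)$ and $\xi'_t(\omega)$ such that $F_t-h_{\xi_t}\otimes h_{\xi_t}\to0$ and $u_t-h_{\xi_t'}\to0$ in probability.
\end{theorem}

For $h\in\HH$, let $\PP^h_o$ be the law of the Doob $h$-process started at $o$. We regard path laws as random probability measures on $C([0,\infty),\RR^n)$, with the weak topology.

\begin{theorem}\label{th:process}
Let $n=2$ and let $\xi$ be as above. As $t\to\infty$,
\[
\bigl(\omega,\ \PP_o(\,\cdot\mid T>t)\bigr)\Rightarrow\bigl(\omega,\ \PP_o^{h_\xi}\bigr).
\]
Under $\PP_o^{h_\xi}$ the process lives forever, $|X_s|\to\infty$, and $X_s/|X_s|\to\xi$.
\end{theorem}

Convergence in law cannot be improved to almost sure convergence, in any dimension.

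\begin{theorem}\label{th:diverge}
Let $n\ge2$. Almost surely, for Lebesgue almost every $\theta\in\Sp^{n-1}$, the family $u_t$ has a limit point in $\HH_\theta$ as $t\to\infty$, and $F_t$ has a limit point that lies in $\HH_\theta$ in each variable. In particular, Davies' conjecture fails for almost every $\Omega$. The laws $\PP_o(\,\cdot\mid T>t)$ almost surely do not converge either.
\end{theorem}

In a multicone domain \cite{CDMPS}, the limit of the kernel is a sum over finitely many branches, and the surviving particle chooses its branch at random. The perforated plane behaves like a domain with a circle of branches. At a typical large time only one of them contributes. It is chosen by the distant obstacles, and the choice keeps changing. We do not know whether $\Ex$ is empty, or whether Theorems \ref{th:martin}--\ref{th:process} hold for $n\ge3$.

The functions $\log h_\theta$ are Busemann functions, and the closest earlier results concern other planar models. For first-passage percolation see Newman \cite{Ne}, Howard and Newman \cite{HN}, and Damron and Hanson \cite{DH}. For directed polymers see Bakhtin and Li \cite{BL}, and Janjigian and Rassoul-Agha \cite{JR}. We borrow from these works the construction of stationary objects as limits in law, their use as barriers, and the principle that a planar ordering leaves only countably many exceptional directions. Limits taken jointly with the environment go back to Aizenman and Wehr \cite{AW}. For undirected models at positive temperature, existence of such stationary objects was proved in \cite{CS,GJR}.

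The main difficulty here is uniqueness. Brownian paths are neither geodesics nor directed, so the usual orderings are not available. We obtain an ordering from the stream function of the current $h'\nabla h-h\nabla h'$, whose sign turns out to depend only on the directions of $h$ and $h'$ (Lemma \ref{le:sign}). Stream functions of this type were used for another purpose in \cite{KSW}. The sign property is a relative of total positivity in planar networks \cite{Fom}.

Section \ref{se:prelim} collects Harnack, ergodic and compactness estimates. Section \ref{se:sub} studies limits along subsequences in any dimension. Section \ref{se:martin} proves Theorem \ref{th:martin}. Section \ref{se:kernel} treats the heat kernel and the exit time, and Section \ref{se:process} treats the conditioned process.

\section{Preliminary results}\label{se:prelim}

We write $B_r=B(0,r)$. The letters $c$ and $C$ denote positive constants that may change from line to line. Every $h\in\HH$ is continuous and subharmonic in all of $\RR^n$.

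\subsection{Harnack inequalities}

We need one fact from percolation theory \cite{MR,DRT}. If $\nu<\nu_c(a)$, the probability that a given unit cube meets a component of $\Ob$ of diameter larger than $r$ is at most $Ce^{-cr}$. Since $\nu_c(a)=a^{-n}\nu_c(1)$, we can fix $\delta>0$ such that the same is true for the union $\Ob^\delta$ of the balls of radius $a+\delta$.

The \emph{hull} of a component of $\Ob^\delta$ is obtained by filling its holes. A hull and its complement are both connected, so its boundary is connected. This boundary is at distance $\delta$ from $\Ob$. Two hulls are either disjoint or nested.

Let $\rho(x)\ge1$ be the least radius such that $\overline B(x,\rho(x))$ contains every hull meeting $\overline B(x,1)$. If such a hull reaches distance $r$ from $x$, its component has diameter at least $r-1$ and contains a point at that distance. Summing over unit cubes, we find that $\rho(x)$ and $\sup_{B(x,1)}\rho$ have exponential tails. In particular, each bounded set meets finitely many hulls.

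Call the maximal hulls \emph{clumps}, and let $\Sigma$ be the complement of their interiors. Then $\Sigma$ is at distance at least $\delta$ from $\Ob$. For a segment $[x,y]$, the set
\begin{equation}\label{eq:detour}
([x,y]\cap\Sigma)\ \cup\ \bigcup\{\partial D:\ D\text{ a clump meeting }[x,y]\}
\end{equation}
is a connected subset of $\Sigma$. Hence $\Sigma$ is connected and unbounded. It lies in one component $\Omega$ of $\RR^n\setminus\Ob$, and all the other components lie inside clumps.

Let $\cl x$ be the clump containing $x$, or $\{x\}$ if there is none. For $h\in\HH$ define
\[
\bar h(x)=\max_{\cl x}h=\max_{\partial\cl x}h>0 .
\]

\begin{lemma}\label{le:harnack}
There is a stationary field $K(x)=C\rho(x)^n$, with all moments finite and with $K(x)=o(|x|)$ almost surely, such that for all $h,h'\in\HH$,
\begin{align}
|\log\bar h(x)-\log\bar h(y)|&\le K(x)&&\text{if }|x-y|\le1,\label{eq:H1}\\
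h(x)/h'(x)&\le e^{K(x)}\,\bar h(x)/\bar h'(x)&&\text{if }x\in\Omega.\label{eq:H2}
\end{align}
Almost surely, $\Omega$ contains arbitrarily large balls.
\end{lemma}

\begin{proof}
If $|x-y|\le1$, the set \eqref{eq:detour} lies in $\overline B(x,\rho(x))$ and contains $\partial\cl x$ and $\partial\cl y$. It is connected, and it is covered by $C\rho(x)^n$ balls of radius $\delta/4$ centred on it. By Harnack's inequality, $\log h$ oscillates on it by at most $K(x)$. This gives \eqref{eq:H1}. It also gives \eqref{eq:H2} on $\partial\cl x$, with the right side evaluated at $x$, and the maximum principle extends that bound to $\cl x\cap\Omega$. The estimate $K(x)=o(|x|)$ follows from the Borel--Cantelli lemma.

The event $\{0\in\Omega\}$ has positive probability and is preserved by deleting Poisson points. So $\{B_r\subset\Omega\}$ has positive probability for every $r$, and ergodicity gives the last claim.
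\end{proof}

The diameter of $\cl x$ is $o(|x|)$. Hence $h\in\HH_\theta$ if and only if $\log\bar h(x)\le\gamma\,\theta\cdot x+o(|x|)$.

Call a measurable function $b:\RR^n\to\RR$ \emph{controlled} if $|b(x)-b(y)|\le K(x)$ whenever $|x-y|\le1$. The next lemma is a standard form of the ergodic theorem for cocycles, compare \cite{BD}.

\begin{lemma}\label{le:ergodic}
\begin{enumerate}[(a)]
\item There is a constant $\Lambda$ with the following property. Almost surely, for each $\e\in(0,\frac12)$ there is $r_0$ such that every controlled $b$ satisfies
\[
|b(x)-b(y)|\le\Lambda\e|x|\qquad\text{for }|x|\ge r_0,\ |x-y|\le\e|x| .
\]
\item Let $b$ be a random controlled function, defined on an extension of the probability space, whose increments are stationary jointly with $\omega$. Then almost surely $b(x)=\zeta\cdot x+o(|x|)$, where $\zeta$ is a random vector independent of $\omega$.
\end{enumerate}
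\end{lemma}

\begin{proof}
Let $\tilde b(x)$ be the average of $b$ over $B(x,1)$. Then $|\tilde b-b|\le K$ and $|\nabla\tilde b|\le nK$. By Morrey's inequality,
\[
|\tilde b(x)-\tilde b(y)|\le Cr\Bigl(\av_{B(x,r)}K^{2n}\Bigr)^{1/2n}\qquad\text{for }|x-y|\le r .
\]
By the ergodic theorem, $K^{2n}(s\,\cdot)$ converges weakly in $L^1_{\rm loc}$ to its mean as $s\to\infty$. Each ball $B(x,\e|x|)$ lies in a dilate, by the factor $|x|$, of one of finitely many balls of radius $2\e$. This proves (a).

In (b), the field $\nabla\tilde b$ is stationary. So $\nabla\tilde b(s\,\cdot)$ converges weakly in $L^{2n}_{\rm loc}$ to a translation invariant random vector $\zeta$. By compact embedding, $\tilde b(sx)/s\to\zeta\cdot x$ locally uniformly. The conditional law of $\zeta$ given $\omega$ is a translation invariant function of $\omega$, so it is deterministic.
\end{proof}

\subsection{Compactness of the ratios}

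The following estimate holds in every domain. It is an entropy computation in the spirit of F\"ollmer's time reversal \cite{Fol}.

\begin{lemma}\label{le:time}
Let $u(t,x)=\PP_x(T>t)$ be the survival probability in any domain of $\RR^n$. For $t\ge2$,
\[
0\le-\partial_t\log u(t,x)\le \frac{C}{t}\Bigl(\log t+\log\frac1{u(t,x)}\Bigr),
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By exhaustion we may assume that the domain is smooth and bounded. For $0<s<t$, put $P_s=p(s,x,\cdot)$ and $U_s=u(t-s,\cdot)$, and let $m=u(t,x)=\int P_sU_s$. Then $-\partial_tu(t,x)=\frac12\int\nabla P_s\cdot\nabla U_s$.

Let $S(s)=\int P_sU_s\log(U_s/P_s)$. Integration by parts gives
\[
S'(s)=\frac12\int P_sU_s\bigl(|\nabla\log U_s|^2+|\nabla\log P_s|^2\bigr)\ge-2\,\partial_tu(t,x).
\]
Since $P_1\le1$, Jensen's inequality gives $-S(1)\le m\log(1/m)$. The probability density $P_t/m$ has second moment about $x$ at most $nt/m$. Comparison with the Gaussian entropy therefore gives
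\[
S(t)=\int P_t\log\frac1{P_t}\le m\log\frac1m+\frac{nm}2\log\frac{2\pi e\,t}m .
\]
Integrating the inequality for $S'$ over $[1,t]$ proves the lemma.
\end{proof}

\begin{lemma}\label{le:compact}
Almost surely, the families $(u_t)_{t\ge3}$ and $(F_t)_{t\ge3}$ are relatively compact, and their limit points as $t\to\infty$ have the following properties.
\begin{enumerate}[(a)]
\item If $u_{t_k}\to f$, then $f\in\HH$, and $\PP_x(T>t_k-s)/\PP_o(T>t_k)\to f(x)$ for all $s$ and $x$.
\item If $F_{t_k}\to F$, then $F$ is symmetric, $F(\cdot,y)\in\HH$ for $y\in\Omega$, and $F(x,y)^2\le F(x,x)F(y,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely the spheres bounding the obstacles meet transversally, so $\Omega$ is locally Lipschitz. We use the parabolic Harnack inequality up to the boundary \cite{Sa}. It says that a nonnegative solution $U$ of the heat equation vanishing on $\partial\Omega$ satisfies $\sup_{B_r}U(t,\cdot)\le C_r\,U(t+1,o)$ for $t\ge1$.

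The functions $\PP_o(T>t)$ and $p(t,o,o)$ decrease in $t$. Hence the numerators of $u_t$ and $F_t$, at all times in $[t-1,t]$, are locally bounded by a constant times the denominators. Interior and boundary H\"older estimates then give relative compactness.

Since $\Omega$ contains arbitrarily large balls, $\log\PP_x(T>t)=o(t)$ for $x\in\Omega$. Lemma \ref{le:time} gives $\PP_x(T>t+s)/\PP_x(T>t)\to1$. For such domains it is also known that $p(t+s,x,y)/p(t,x,y)\to1$, see \cite{Da,CMS99} or \cite[Lemma 2.2]{CDMPS}. The limits are thus time independent solutions of the heat equation. They equal $1$ at the base point, so they are positive in $\Omega$. The inequality in (b) is the Cauchy--Schwarz inequality for $p$.
\end{proof}

We also use a standard fact about stable convergence \cite{JM}.

\begin{lemma}\label{le:stable}
Let $Y_t(\omega)$, $t\ge3$, be a continuous process in a Polish space, with almost surely relatively compact range. Then the laws of $(\omega,Y_t)$ are tight. Suppose that $(\omega,Y_{t_k})\Rightarrow(\omega,Y)$ with $t_k\to\infty$. Then
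\[
\mathbf E\,\Phi(\omega,Y_{t_k})\to\mathbf E\,\Phi(\omega,Y)
\]
for every bounded measurable $\Phi$ that is continuous in its second argument. In particular, $Y$ is almost surely a limit point of $Y_t(\omega)$ as $t\to\infty$.
\end{lemma}

For the last assertion, take for $\Phi$ the distance to the set of limit points, truncated at $1$.

A rigid motion acts on a pair $(\omega,f)$ by moving both members and renormalising $f$ at the new base point. This action preserves the laws of $(\omega,u_t)$ and $(\omega,F_t)$. By Lemma \ref{le:compact}, the renormalising constants stay between positive bounds that do not depend on $t$. Lemma \ref{le:stable} therefore shows that \emph{every subsequential limit in law is invariant under rigid motions}.

\section{Asymptotics along subsequences}\label{se:sub}

In this section $n\ge2$ is arbitrary. Say that $h\in\HH$ has \emph{slope} $\zeta$ if $\log\bar h(x)=\zeta\cdot x+o(|x|)$.

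\begin{lemma}\label{le:slope}
Let $(\omega,f)$ be a subsequential limit in law of $(\omega,u_t)$. Almost surely $f$ has a slope $\zeta\ne0$. The vector $\zeta$ is independent of $\omega$, and its law is rotation invariant.
\end{lemma}

\begin{proof}
By Lemmas \ref{le:compact} and \ref{le:stable}, $f\in\HH$. Apply Lemma \ref{le:ergodic}(b) to $\log\bar f$, and use the invariance under rotations. It remains to exclude $\zeta=0$.

Let $q_r(x)$ be the probability that Brownian motion from $x$ reaches $\partial B(x,r)$ before $\Ob$. The $a$-neighbourhood of any such path has volume at least $cr$, so $\mathbf E\,q_r(x)\le e^{-c\nu r}$. By the Borel--Cantelli lemma, almost surely $q_r(x)$ decays exponentially in $r$ for every rational $x$. Since $f(x)\le q_r(x)\max_{\partial B(x,r)}f$, the slope cannot vanish.
\end{proof}

The same estimate shows that $\PP_x(T<\infty)=1$ for all $x\in\Omega$.

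Fix one such limit, and let $\gamma>0$ be any point in the support of the law of $|\zeta|$. By independence and rotation invariance, almost surely:
\begin{equation}\label{eq:dense}
\text{every point of the sphere }\gamma\,\Sp^{n-1}\text{ is a limit of slopes of functions in }\HH .
\end{equation}
These functions will serve as barriers. Put $\Co(\theta,\e)=\{x\ne0:\ |x/|x|-\theta|<\e\}$.

\begin{lemma}\label{le:barrier}
Almost surely, the following hold for every $\e>0$.
\begin{enumerate}[(a)]
\item There is $H\in\HH$ with $\log\bar H(x)\ge(\gamma-\e)|x|$ for all large $|x|$.
\item For each $\theta\in\Sp^{n-1}$ there are $r_0$ and $g\in\HH$, with slope within $\e$ of $\gamma\theta$, that have the following property. Let $f:\Omega\to(0,\infty]$ be continuous and superharmonic with $f(o)=1$, and let $r>r_0$. Then some path in $\Omega\cap\overline B_r$ joins $o$ to $\partial B_r$, stays in $B_{r_0}\cup\Co(\theta,\e)$, and satisfies $f\le g$ at all of its points.
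\end{enumerate}
\end{lemma}

\begin{proof}
For (a), add finitely many functions whose slopes approximate a fine net of the sphere in \eqref{eq:dense}.

For (b), let $0<\e'<\min(\e,\gamma\e^2/6)$. Take $H$ as in (a) for $\e'$, and take $g$ with slope within $\e'$ of $\gamma\theta$. Normalise them by $H(o)=1$ and $g(o)=3$. The function $w=g-f-H$ is subharmonic in $\Omega$, has $w(o)=1$, and has nonpositive upper limits on $\partial\Omega$. By the maximum principle, the component of $\{w>0\}$ containing $o$ is unbounded.

On this component $f<g$ and $H<g$. By \eqref{eq:H2}, the second inequality implies $\bar H\le e^K\bar g$. Hence, on the component,
\[
(\gamma-\e')|x|\le\gamma\,\theta\cdot x+2\e'|x|\qquad\text{for }|x|\ge r_0,
\]
where $r_0>|o|$ does not depend on $f$. This forces $x\in\Co(\theta,\e)$.
\end{proof}

\begin{proposition}\label{pr:growth}
Almost surely, every $h\in\HH$ satisfies $\limsup_{x\to\infty}|x|^{-1}\log h(x)=\gamma$. Moreover, for every $\e>0$ there is $C_\e=C_\e(\omega)$ such that
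\begin{equation}\label{eq:upper}
h(x)\le C_\e\,e^{(\gamma+\e)|x|}\,h(o)\qquad\text{for all }h\in\HH,\ x\in\RR^n .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the upper limit is smaller than $\gamma$. By \eqref{eq:H2} and Lemma \ref{le:barrier}(a), $h/H\to0$ at infinity for a suitable $H$. The maximum principle gives $h=0$, a contradiction.

For \eqref{eq:upper}, take a finite $\e$-net of directions $\theta_j$, and the corresponding functions $g_j$ of Lemma \ref{le:barrier}(b). Let $h(o)=1$ and let $|x|=r$ be large. For some $j$, the lemma gives $y\in\Omega$ with $|y|=r$, $|y-x|\le2\e r$ and $h(y)\le g_j(y)$. By \eqref{eq:H2}, $\bar h(y)\le e^{K(y)}\bar g_j(y)$. Lemma \ref{le:ergodic}(a) now yields
\[
\log h(x)\le(\gamma+\e+2\Lambda\e)r+o(r),
\]
uniformly in $h$. The maximum principle takes care of bounded $x$. Since $\e$ is arbitrary, \eqref{eq:upper} follows.
\end{proof}

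It follows that $\gamma$ does not depend on the choices made above, and that every slope has length $\gamma$.

\begin{proposition}\label{pr:limits}
\begin{enumerate}[(a)]
\item If $(\omega,f)$ is a subsequential limit in law of $(\omega,u_t)$, then $f\in\HH_\xi$ for a direction $\xi$ that is uniform on $\Sp^{n-1}$ and independent of $\omega$.
\item If $(\omega,F)$ is a subsequential limit in law of $(\omega,F_t)$, then there is such a direction $\xi$ with $F(\cdot,y)\in\HH_\xi$ for all $y\in\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Lemma \ref{le:slope}, with $\xi=\zeta/\gamma$.

For (b), let $b(x)=\frac12\log\max_{\cl x\times\cl x}F$. Applying \eqref{eq:H1} in each variable shows that $b$ is controlled. By Lemma \ref{le:ergodic}(b), $b(x)=\zeta\cdot x+o(|x|)$, where $\zeta$ is independent of $\omega$ and has a rotation invariant law.

By Lemma \ref{le:compact}(b), $\log F(x,y)\le b(x)+b(y)$. Proposition \ref{pr:growth}, applied to $F(\cdot,y)$, gives $|\zeta|\ge\gamma$. Applying \eqref{eq:upper} in each variable gives $|\zeta|\le\gamma$. Take $\xi=\zeta/\gamma$.
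\end{proof}

\section{The Martin boundary in the plane}\label{se:martin}

In this section $n=2$. We fix a realisation for which the preceding results hold. Until the last paragraph of the section, the arguments are deterministic.

\subsection{Directions of Martin kernels}

Put $M_z=G(\cdot,z)/G(o,z)$. As $z\to\infty$, these functions are harmonic in larger and larger parts of $\Omega$. The proof of \eqref{eq:H2} bounds them on each fixed ball by a multiple of a fixed element of $\HH$. So they are relatively compact, and their limit points lie in $\HH$.

\begin{lemma}\label{le:direction}
If $z_k\to\infty$, $z_k/|z_k|\to\theta$ and $M_{z_k}\to h$, then $h\in\HH_\theta$.
\end{lemma}

\begin{proof}
Let $\e$ be small, and let $\theta_\pm$ be the rotations of $\theta$ by the angles $\pm3\e$. Lemma \ref{le:barrier}(b) gives functions $g_\pm$ for these directions, and a common radius $r_0$.

Fix $x\in\Omega$ outside $\overline B_{r_0}\cup\Co(\theta,5\e)$. Let $k$ be so large that $z_k\in\Co(\theta,\e)\setminus\overline B_{r_0}$, and let $r>\max(|x|,|z_k|)$. The lemma gives paths $\Gamma_\pm$ from $o$ to $\partial B_r$, contained in $B_{r_0}\cup\Co(\theta_\pm,\e)$, on which $M_{z_k}\le g_\pm$.

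The outward radial segments from $x$ and from $z_k$ to $\partial B_r$ avoid these paths. Their endpoints alternate on $\partial B_r$ with the endpoints of $\Gamma_+$ and $\Gamma_-$. Hence $\Gamma_+\cup\Gamma_-$ separates $x$ from $z_k$ in $B_r$.

Let $G_r\le G$ be the Green function of $\Omega\cap B_r$. Apply the maximum principle in the component of $(\Omega\cap B_r)\setminus(\Gamma_+\cup\Gamma_-)$ that contains $x$. It gives
\[
G_r(x,z_k)/G(o,z_k)\le g_+(x)+g_-(x).
\]
Let $r\to\infty$ and then $k\to\infty$. We obtain $\log h(x)\le\gamma\,\theta\cdot x+C\e|x|$ for large $x$ outside $\Co(\theta,5\e)$. Inside that cone the same bound follows from \eqref{eq:upper}. Since $\e$ is arbitrary, $h\in\HH_\theta$.
\end{proof}

\subsection{The stream function}

For $h,h'\in\HH$ consider the current
\[
J=h'\nabla h-h\nabla h'.
\]
Nonnegative continuous subharmonic functions lie in $H^1_{\rm loc}$ and satisfy Caccioppoli's inequality. Therefore
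\begin{equation}\label{eq:cacc}
\|J\|_{L^2(B(x,1))}\le C\sup_{B(x,2)}h\ \sup_{B(x,2)}h' .
\end{equation}
For a smooth function $\eta$,
\begin{equation}\label{eq:div}
J\cdot\nabla\eta=\nabla h\cdot\nabla(\eta h')-\nabla h'\cdot\nabla(\eta h).
\end{equation}
If $\eta$ has compact support, then $\eta h$ and $\eta h'$ lie in $H^1_0(\Omega)$, and both terms on the right integrate to zero. So $J$ is divergence free in the whole plane, obstacles included. Hence $J=\nabla^\perp\psi:=(\partial_2\psi,-\partial_1\psi)$ for some $\psi\in H^1_{\rm loc}(\RR^2)$, unique up to a constant.

To choose the constant, fix a direction $\theta_0$. Let $A$ be the arc of directions within angle $\pi/4$ of $\theta_0$, ordered counterclockwise. Call a function $h$ \emph{$N$-small} if
\[
\sup_{B(-s\theta_0,2)}h\le Ne^{-\gamma s/2}\qquad\text{for all }s\ge0 .
\]
Every $h\in\HH_\theta$ with $\theta\in A$ is $N$-small for some $N$.

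If $h$ and $h'$ are $N$-small, \eqref{eq:cacc} shows that the average of $\psi$ over $B(-s\theta_0,1)$ converges as $s\to\infty$. Let $\psi[h,h']$ be the stream function for which this limit is zero. Then $\psi[h',h]=-\psi[h,h']$, and
\begin{equation}\label{eq:ray}
\av_{B_1}\psi=\int_0^\infty\av_{B(-s\theta_0,1)}\theta_0\cdot\nabla\psi\ ds .
\end{equation}

\begin{lemma}\label{le:cont}
Suppose that $h_k\to h$ and $h'_k\to h'$ locally uniformly, and that all these functions belong to $\HH$ and are $N$-small for the same $N$. Then $\psi[h_k,h'_k]\to\psi[h,h']$ in $H^1_{\rm loc}$.
\end{lemma}

\begin{proof}
The function $|h_k-h|$ is subharmonic in $\RR^2$. By Caccioppoli's inequality, $\nabla h_k\to\nabla h$ in $L^2_{\rm loc}$, and likewise for $h_k'$. So the currents converge in $L^2_{\rm loc}$. The averages \eqref{eq:ray} converge by \eqref{eq:cacc} and dominated convergence.
\end{proof}

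The next lemma provides the ordering on which uniqueness rests.

\begin{lemma}\label{le:sign}
Let $\theta,\theta'\in A$ with $\theta<\theta'$. If $h\in\HH_\theta$ and $h'\in\HH_{\theta'}$, then $\psi[h,h']\ge0$.
\end{lemma}

\begin{proof}
\emph{Step 1: separation of the boundary values.}
Choose disjoint closed arcs $I,I'$ in the half circle facing $\theta_0$. Choose smooth functions $\chi,\chi':\Sp^1\to[0,1]$ supported in $I,I'$, and equal to $1$ near $\theta,\theta'$ respectively.

Let $D=\Omega\cap B_r$. Let $v=v_r$ be harmonic in $D$, zero on $\partial\Omega$, and equal to $\chi(x/r)h(x)$ on $\partial B_r$. Define $v'=v'_r$ in the same way from $\chi'$ and $h'$. Extended by zero to $\overline B_r$, these functions are continuous and lie in $H^1(B_r)$. They satisfy $0\le v\le h$ and $0\le v'\le h'$.

Where $\chi(x/r)\ne1$ on $\partial B_r$, we have $\theta\cdot x\le(1-c)r$. By \eqref{eq:H2} and Lemma \ref{le:barrier}(a), there are $H\in\HH$ and $c'>0$ such that $h\le e^{-c'r}H$ at those points, for all large $r$. The maximum principle gives $0\le h-v_r\le e^{-c'r}H$ in $D$. Thus $v_r\to h$ locally uniformly as $r\to\infty$, and similarly $v'_r\to h'$.

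\emph{Step 2: the sign on the circle.}
By \eqref{eq:div}, the current $J_r=v'\nabla v-v\nabla v'$ is divergence free in $B_r$. Write $J_r=\nabla^\perp\psi_r$ with $\psi_r\in H^1(B_r)$. Let $\partial_\tau$ be the counterclockwise derivative along $\partial B_r$. For $\eta\in C^\infty(\overline B_r)$,
\[
-\int_{\partial B_r}\psi_r\,\partial_\tau\eta=\int_{B_r}J_r\cdot\nabla\eta
=\int\nabla v\cdot\nabla(\eta v')-\int\nabla v'\cdot\nabla(\eta v).
\]

Suppose that $\eta\ge0$ vanishes near the arc $rI'$. Then $\eta v'\in H^1_0(D)$, so the first integral on the right is zero. The function $\eta v\min(v'/\e,1)$ also lies in $H^1_0(D)$. Testing the equation for $v'$ with it gives
\[
\int\min(v'/\e,1)\,\nabla v'\cdot\nabla(\eta v)=-\frac1\e\int_{\{v'<\e\}}\eta v\,|\nabla v'|^2\le0 .
\]
Letting $\e\to0$, we find $\int\nabla v'\cdot\nabla(\eta v)\le0$. Therefore $\partial_\tau\psi_r\ge0$ on $\partial B_r\setminus rI'$, in the sense of distributions. By symmetry, $\partial_\tau\psi_r\le0$ on $\partial B_r\setminus rI$.

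The trace of $\psi_r$ is thus constant on each of the two arcs complementary to $rI\cup rI'$. Normalise it to vanish on the arc containing $-r\theta_0$. Moving counterclockwise from there, the trace is nondecreasing across $rI$, and then nonincreasing across $rI'$, where it returns to zero. So it is nonnegative, and $\psi_r^-=\max(-\psi_r,0)$ belongs to $H^1_0(B_r)$.

\emph{Step 3: the sign in the disc.}
For every $\phi\in H^1(B_r)$ we have $\int\nabla^\perp\psi_r^-\cdot\nabla\phi=0$. In other words, $\int_{\{\psi_r<0\}}J_r\cdot\nabla\phi=0$. Take $\phi=v/(v+v'+\e)$, whose gradient is $(J_r+\e\nabla v)/(v+v'+\e)^2$. Since $|J_r|\le(v+v')(|\nabla v|+|\nabla v'|)$, we get
\[
\int_{\{\psi_r<0\}}\frac{|J_r|^2}{(v+v'+\e)^2}
\le\int_{B_r}\frac{\e\,(v+v')}{(v+v'+\e)^2}\,\bigl(|\nabla v|+|\nabla v'|\bigr)^2 .
\]
As $\e\to0$, the right side tends to zero by dominated convergence, while the left side is nondecreasing. Hence $J_r=0$ almost everywhere on $\{\psi_r<0\}$. This means that $\nabla\psi_r^-=0$, and so $\psi_r\ge0$.

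\emph{Step 4: the limit.}
Extend $v_r$, $v_r'$ and $\psi_r$ by zero outside $B_r$. All three have zero trace on the arc containing $-r\theta_0$. So, near the ray $\{-s\theta_0:s\ge0\}$, the functions $v_r$ and $v_r'$ are subharmonic, $\psi_r$ is in $H^1$, and \eqref{eq:cacc} and \eqref{eq:ray} hold. Since $v_r\le h$ and $v'_r\le h'$, these functions are $N$-small with $N$ independent of $r$. The proof of Lemma \ref{le:cont} now shows that $\psi_r\to\psi[h,h']$ in $H^1_{\rm loc}$. The limit is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{th:martin}}

The set $\Sigma\subset\Omega$ comes within $o(|x|)$ of every point $x$. So $\Omega$ contains sequences going to infinity in every direction, and Lemma \ref{le:direction} shows that every $\HH_\theta$ is nonempty.

Let $h\in\HH$ be minimal, with $h(o)=1$. By Martin's theorem, $h=\lim M_{z_k}$ for a sequence with no accumulation point in $\Omega$. Suppose that $(z_k)$ has a bounded subsequence. Enclose it in the interior of a bounded set with boundary in $\Sigma$, namely a ball together with the clumps that meet it. Along the subsequence, the functions $M_{z_k}$ are uniformly bounded on that boundary. By the maximum principle for $G_r$, they are uniformly bounded outside the set. Then $h$ is bounded, contrary to Proposition \ref{pr:growth}. So $z_k\to\infty$, and Lemma \ref{le:direction}, applied to a subsequence, proves (i).

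Let $\Ex$ be the set of $\theta$ for which $\HH_\theta$ contains two different functions $f_\theta,f'_\theta$ that equal $1$ at $o$. Suppose that $\Ex$ is uncountable. Then, for some arc $A$ as above and some $N$, both functions are $N$-small for uncountably many $\theta\in\Ex\cap A$.

The space $C(\RR^2)^2$ is separable and metrisable. So among these directions there are $\theta$ and $\theta_k\ne\theta$ such that
\[
(f_{\theta_k},f'_{\theta_k})\to(f_\theta,f'_\theta).
\]
Along a subsequence, all the $\theta_k$ lie on the same side of $\theta$, say $\theta_k>\theta$. By Lemma \ref{le:sign},
\[
\psi[f_\theta,f'_{\theta_k}]\ge0,\qquad \psi[f'_\theta,f_{\theta_k}]\ge0 .
\]
If instead $\theta_k<\theta$, both inequalities are reversed. In either case, Lemma \ref{le:cont} and antisymmetry give $\psi[f_\theta,f'_\theta]=0$. The current then vanishes, so $f_\theta/f'_\theta$ is constant in $\Omega$. This is a contradiction, and $\Ex$ is countable.

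Let $\theta\notin\Ex$. Any positive harmonic function below $h_\theta$ lies in $\HH_\theta$, so $h_\theta$ is minimal. The convergence of $M_z$ follows from compactness and Lemma \ref{le:direction}. For continuity, let $\theta_k\to\theta$ outside $\Ex$. Choose $z_k\in\Co(\theta_k,1/k)$ with $|z_k|\ge k$ and $M_{z_k}$ within $1/k$ of $h_{\theta_k}$. Then $M_{z_k}\to h_\theta$, and hence $h_{\theta_k}\to h_\theta$.

Finally, the set $\{(\omega,\theta):\theta\in\Ex(\omega)\}$ is a projection of a Borel set, so it is universally measurable. By Fubini's theorem, $\mathbf P(\theta\in\Ex)=0$ for almost every $\theta$. By rotation invariance, this holds for every $\theta$.\qed

\section{Asymptotics for the heat kernel and the exit time}\label{se:kernel}

\subsection{Proof of Theorem \ref{th:kernel}}

By Lemmas \ref{le:compact} and \ref{le:stable}, the laws of $(\omega,F_t)$ are tight. Let $(\omega,F)$ be a subsequential limit, and let $\xi$ be the direction given by Proposition \ref{pr:limits}(b). It is uniform and independent of $\omega$, so almost surely $\xi\notin\Ex(\omega)$.

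By Theorem \ref{th:martin}, $F(x,y)=c(y)h_\xi(x)$ for some function $c$. Symmetry and the normalisation $F(o,o)=1$ give $F=h_\xi\otimes h_\xi$. All subsequential limits therefore have the same law, which proves convergence. The proof for $u_t$ is the same, using Proposition \ref{pr:limits}(a).

For the last assertion, let $d\le1$ be a translation invariant metric for uniform convergence on compact sets. Let $Q$ be a fixed countable dense set of directions. It is almost surely disjoint from $\Ex$. Put
\[
\Phi(\omega,F)=\inf_{\theta\in Q}d(F,h_\theta\otimes h_\theta).
\]
By continuity of $\theta\mapsto h_\theta$, we have $\Phi(\omega,h_\xi\otimes h_\xi)=0$ almost surely. Lemma \ref{le:stable} gives $\mathbf E\,\Phi(\omega,F_t)\to0$. Let $\xi_t$ be the first element of $Q$ that attains the infimum to within $1/t$. The directions $\xi'_t$ are constructed in the same way from $u_t$.\qed

\subsection{Limit points of the ratios}

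Let $n\ge2$, and let $(\omega,f)$ be a subsequential limit in law of $(\omega,u_t)$. By Lemma \ref{le:stable}, $f$ is almost surely a limit point of $u_t(\omega)$. By Proposition \ref{pr:limits}, $f\in\HH_\xi$, and the conditional law of $\xi$ given $\omega$ is uniform.

Hence, for almost every $\omega$, almost every cone $\HH_\theta$ contains a limit point of $u_t(\omega)$. The same argument applies to $F_t$. The cones are disjoint, so both families have uncountably many limit points. This proves the assertions of Theorem \ref{th:diverge} about $u_t$ and $F_t$.

The set of limit points is closed. Combining the above with Theorem \ref{th:martin}, we obtain the following.

\begin{corollary}
Let $n=2$. Almost surely, for every $\theta\notin\Ex$ there are times $t_k\to\infty$ such that
\[
\frac{p(t_k,x,y)}{p(t_k,o,o)}\longrightarrow h_\theta(x)h_\theta(y)
\]
uniformly on compact sets.
\end{corollary}

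\section{The process conditioned to survive}\label{se:process}

Let $n\ge2$, and let $h\in\HH$ with $h(o)=1$. By \eqref{eq:upper}, the local martingale $h(X_{s\wedge T})$ is dominated on each bounded time interval by an integrable random variable. It is therefore a martingale. So $\PP^h_o$ has infinite lifetime, and its density with respect to $\PP_o$ on the $\sigma$-field $\mathcal F_s$ is $h(X_s)\mathbf 1_{\{T>s\}}$.

\begin{lemma}\label{le:process}
Almost surely the following hold.
\begin{enumerate}[(a)]
\item If $t_k\to\infty$ and $u_{t_k}\to h$, then $\PP_o(\,\cdot\mid T>t_k)\to\PP^h_o$ in total variation on each $\mathcal F_s$.
\item If $h\in\HH_\theta$, then under $\PP^h_o$ we have $|X_s|\to\infty$ and $X_s/|X_s|\to\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $t_k>s$, the conditioned law has density
\[
\mathbf 1_{\{T>s\}}\,\frac{\PP_{X_s}(T>t_k-s)}{\PP_o(T>t_k)}
\]
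on $\mathcal F_s$. By Lemma \ref{le:compact}(a), this converges pointwise to the probability density $h(X_s)\mathbf 1_{\{T>s\}}$. Scheff\'e's lemma gives the claim.

(b) Let $\sigma$ be the time of the first visit to $\overline B_r$ after time $s$. Then
\[
\PP^h_o(\sigma<\infty)=\EE_o\bigl[h(X_\sigma);\ \sigma<T\bigr]\le\PP_o(T>s)\,\max_{\overline B_r}h .
\]
The right side tends to zero as $s\to\infty$. Hence $|X_s|\to\infty$.

Take $H$ as in Lemma \ref{le:barrier}(a). Under $\PP^h_o$, the process $H(X_s)/h(X_s)$ is a nonnegative supermartingale, so its paths are bounded. By \eqref{eq:H2},
\[
\gamma\,\theta\cdot X_s\ge(\gamma-\e)|X_s|-o(|X_s|).
\]
Letting $\e\to0$ along a sequence proves that $X_s/|X_s|\to\theta$.
\end{proof}

\subsection{Proof of Theorems \ref{th:process} and \ref{th:diverge}}

Write $Q_t=\PP_o(\,\cdot\mid T>t)$. By Lemmas \ref{le:compact} and \ref{le:process}(a), the family $(u_t,Q_t)_{t\ge3}$ is almost surely relatively compact. Its limit points as $t\to\infty$ are the pairs $(h,\PP^h_o)$, where $h$ is a limit point of $u_t$.

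By Lemma \ref{le:stable}, every subsequential limit in law of $(\omega,u_t,Q_t)$ has the form $(\omega,f,\PP^f_o)$. If $n=2$, Theorem \ref{th:kernel} shows that $(\omega,f)$ has the law of $(\omega,h_\xi)$. Together with Lemma \ref{le:process}(b), this proves Theorem \ref{th:process}.

In any dimension, Section \ref{se:kernel} shows that $u_t$ has limit points in $\HH_\theta$ for almost every $\theta$. The corresponding limit points of $Q_t$ are distinct, by Lemma \ref{le:process}(b). This completes the proof of Theorem \ref{th:diverge}.\qed

\begin{thebibliography}{99}

\bibitem{ATT} D. Ahlberg, V. Tassion and A. Teixeira, Sharpness of the phase transition for continuum percolation in $\RR^2$, \emph{Probab. Theory Related Fields} 172 (2018).

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).

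\bibitem{BL} Y. Bakhtin and L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{BS} R. Ba\~nuelos and R. G. Smits, Brownian motion in cones, \emph{Probab. Theory Related Fields} 108 (1997).

\bibitem{BD} D. Boivin and Y. Derriennic, The ergodic theorem for additive cocycles of $\mathbb Z^d$ or $\RR^d$, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{CS} P. Cardaliaguet and P. E. Souganidis, On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations, \emph{C. R. Math. Acad. Sci. Paris} 355 (2017).

\bibitem{CDMPS} P. Collet, M. Duarte, S. Mart\'inez, A. Prat-Waldron and J. San Mart\'in, Asymptotics for the heat kernel in multicone domains, arXiv:1501.04595.

\bibitem{CMS99} P. Collet, S. Mart\'inez and J. San Mart\'in, Ratio limit theorems for a Brownian motion killed at the boundary of a Benedicks domain, \emph{Ann. Probab.} 27 (1999).

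\bibitem{CMS00} P. Collet, S. Mart\'inez and J. San Mart\'in, Asymptotic behaviour of a Brownian motion on exterior domains, \emph{Probab. Theory Related Fields} 116 (2000).

\bibitem{DH} M. Damron and J. Hanson, Busemann functions and infinite geodesics in two-dimensional first-passage percolation, \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{Da} E. B. Davies, Non-Gaussian aspects of heat kernel behaviour, \emph{J. London Math. Soc.} 55 (1997).

\bibitem{DX} J. Ding and C. Xu, Localization for random walks among random obstacles in a single Euclidean ball, \emph{Comm. Math. Phys.} 375 (2020).

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Subcritical phase of $d$-dimensional Poisson--Boolean percolation and its vacant set, \emph{Ann. H. Lebesgue} 3 (2020).

\bibitem{Fol} H. F\"ollmer, An entropy approach to the time reversal of diffusion processes, in \emph{Stochastic Differential Systems}, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985.

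\bibitem{Fom} S. Fomin, Loop-erased walks and total positivity, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{GJR} S. Groathouse, C. Janjigian and F. Rassoul-Agha, Existence of generalized Busemann functions and Gibbs measures for random walks in random potentials, preprint, 2023.

\bibitem{HN} C. D. Howard and C. M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation, \emph{Ann. Probab.} 29 (2001).

\bibitem{JM} J. Jacod and J. M\'emin, Sur un type de convergence interm\'ediaire entre la convergence en loi et la convergence en probabilit\'e, in \emph{S\'eminaire de Probabilit\'es XV}, Lecture Notes in Math. 850, Springer, 1981.

\bibitem{JR} C. Janjigian and F. Rassoul-Agha, Busemann functions and Gibbs measures in directed polymer models on $\mathbb Z^2$, \emph{Ann. Probab.} 48 (2020).

\bibitem{KSW} C. Kenig, L. Silvestre and J.-N. Wang, On Landis' conjecture in the plane, \emph{Comm. Partial Differential Equations} 40 (2015).

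\bibitem{Ko} G. Kozma, A graph counterexample to Davies' conjecture, \emph{Rev. Mat. Iberoam.} 30 (2014).

\bibitem{Li} B. Li, A two-ended warped product manifold does not satisfy the strong ratio limit property, arXiv:2611.39394.

\bibitem{MR} R. Meester and R. Roy, \emph{Continuum Percolation}, Cambridge University Press, 1996.

\bibitem{Ne} C. M. Newman, A surface view of first-passage percolation, in \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, Birkh\"auser, 1995.

\bibitem{Pi} Y. Pinchover, Some aspects of large time behavior of the heat kernel: an overview with perspectives, arXiv:1209.0665.

\bibitem{Sa} S. Salsa, Some properties of nonnegative solutions of parabolic differential operators, \emph{Ann. Mat. Pura Appl.} 128 (1981).

\bibitem{Sz} A.-S. Sznitman, \emph{Brownian Motion, Obstacles and Random Media}, Springer, 1998.

\end{thebibliography}

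\end{document}
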